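\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\dif}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\en}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\allowdisplaybreaks

\begin{document}

\title[The heat equation for self-consistent anharmonic crystals]{The nonlinear heat equation for anharmonic crystals with self-consistent reservoirs: a non-autonomous approach}
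\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the nonlinear heat equation, under diffusive scaling, from a pinned anharmonic crystal whose atoms are coupled to self-consistent Langevin reservoirs. The result holds in every dimension, for every positive friction and every positive Lipschitz initial temperature, and it covers the $\phi^4$ crystal with any coupling constant. The conductivity is given by the Green--Kubo formula. The convergence is uniform in space and over all times, with or without external heat baths. Such a limit was previously known for this model only when the forces are harmonic. Following the non-autonomous method of Hou, Li and Xie, we freeze the law in the coefficients and expand the distribution of the resulting linear system around equilibrium. Conservation of energy makes the feedback of the law exactly critical, so that no contraction is available. We replace it by a Liouville theorem for the linearized feedback.
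\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The object of this paper is the following system of oscillators on the discrete torus $\Lambda_N=(\Z/N\Z)^d$, with $d\ge1$ and $N\geq3$:
\begin{equation}\label{sde}
\left\{\begin{aligned}
\dif q_x&=p_x\,\dif t,\\
\dif p_x&=-\partial_{q_x}\Phi(q)\,\dif t-\gamma p_x\,\dif t+\sqrt{2\gamma T_x(t)}\,\dif W_x .
\end{aligned}\right.
\end{equation}
Here $\omega_x=(q_x,p_x)\in\R^2$, the friction $\gamma$ is positive, the $W_x$ are independent Brownian motions, and
\[
\Phi(q)=\sum_xU(q_x)+\sum_x\sum_{i=1}^dV(q_{x+e_i}-q_x).
\]
The temperatures are determined by the law of the solution:
\begin{equation}\label{sc}
T_x(t)=\E\,p_x(t)^2\quad(x\notin\cB_N),\qquad T_x(t)=\Theta_0(x/N)\quad(x\in\cB_N).
\end{equation}
In this condition $\Theta_0$ is a positive Lipschitz function on $\TT^d=(\R/\Z)^d$, and
\[
\cB_N=\{x:\ x_1=\lfloor Nb\rfloor\text{ for some }b\in\Gamma\},
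\]
where $\Gamma\subset[0,1)$ is finite and may be empty. The planes in $\cB_N$ carry external heat baths. Every other reservoir is \emph{self-consistent}: on average it exchanges no energy with its atom. Indeed, define the local energies and currents by
\[
h_x=\frac{p_x^2}2+U(q_x)+\frac12\sum_{y\sim x}V(q_y-q_x),\qquad
j^i_x=-\frac{p_x+p_{x+e_i}}2\,V'(q_{x+e_i}-q_x).
\]
For even $V$, It\^o's formula gives
\begin{equation}\label{cons}
\frac{\dif}{\dif t}\E h_x=-\sum_i\big(\E j^i_x-\E j^i_{x-e_i}\big),\qquad x\notin\cB_N .
\end{equation}
Thus heat is carried by the Hamiltonian forces alone. We write $H=\sum_xh_x$. The \emph{local Gibbs measure} with profile $(\vartheta_x)$ has density proportional to $\exp(-\sum_xh_x/\vartheta_x)$, and it is denoted by $\mu_{N,\theta}$ when $\vartheta\equiv\theta$. The McKean--Vlasov system \eqref{sde}--\eqref{sc} is started from the local Gibbs measure with profile $\Theta_0(x/N)$.

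\medskip
Deriving Fourier's law and the heat equation from an anharmonic lattice is a central problem of non-equilibrium statistical mechanics \cite{BLR,LLP}. The standard example is the $\phi^4$ crystal, see \cite{ALS}. Since the Hamiltonian problem is out of reach, one adds a bulk noise that conserves energy, either pathwise or on average. Noise of the second kind was introduced by Bolsterli, Rich and Visscher \cite{BRV}. For harmonic crystals, Bonetto, Lebowitz and Lukkarinen \cite{BLL} proved the stationary Fourier law. In the harmonic case the second moments of \eqref{sde}--\eqref{sc} solve the same closed equations as those of the velocity flip model (compare \cite{DVL}), and the heat equation for that chain is derived in \cite{Sim,Luk}. Further hydrodynamic limits for harmonic chains are in \cite{Be,CLO} and in the recent papers \cite{KOS,LW}.

Much less is known for anharmonic forces. The closest work is that of Bonetto, Lebowitz, Lukkarinen and Olla \cite{BLLO}. For potentials of quadratic growth they construct stationary self-consistent profiles and bound the Green--Kubo conductivity. They leave open whether the temperatures stay bounded as $N\to\infty$. A first order perturbative computation is given in \cite{PF}. For noises that conserve energy pathwise, Olla and Sasada \cite{OS} treat equilibrium fluctuations, and Liverani and Olla \cite{LO} a weak coupling limit. Functional inequalities for weakly anharmonic steady states are obtained in \cite{Lu}. As far as we know, the literature contains {\bf no derivation of the heat equation for an anharmonic self-consistent crystal}, in any dimension.

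There are two obstacles. The moment equations do not close, and no maximum principle is known for the temperatures. Moreover, the relative entropy method \cite{Yau} only controls averages of quantities that grow like the energy. The current here is not a gradient, and its square, which grows faster than the energy, enters the estimates.

\medskip
We solve this problem with an idea of Hou, Li and Xie \cite{HLX}. For slow--fast McKean--Vlasov equations, they freeze the laws in the coefficients and describe the distribution of the fast motion in the resulting linear, non-autonomous system. Their tool is a long time estimate for a Kolmogorov equation. Only afterwards do they return to the nonlinear system. In \eqref{sde} the fast motion is the whole crystal and the slow variable is the temperature profile. {\bf The main features of our result are the following.}

\smallskip
{\bf (i) No small parameter.} The dimension, the friction, the anharmonicity and the temperature differences are arbitrary. The pinning potential may be a uniformly convex polynomial of any degree.

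\smallskip
{\bf (ii) Pointwise convergence for all times.} The temperatures and all local observables converge at every site, uniformly on $[0,\infty)$. In particular the temperatures obey the maximum principle asymptotically.

\smallskip
{\bf (iii) Critical feedback.} In \cite{HLX} the fast equation depends weakly on its own law, and the argument closes by contraction. Here the feedback kernel has total mass one, and we have no information on its sign. We use a coercivity estimate and a blow-up argument in place of the contraction.

\subsection{Formal derivation: local equilibrium carries no current}
Suppose that the law near the site $x$ is replaced by $\mu_{N,T_x(t)}$. Then \eqref{sc} becomes an identity and all currents vanish, so nothing is learned about $T$. The evolution is decided by the first correction to local equilibrium.

Let $P_s$ be the semigroup of the \emph{frozen system}, that is, of \eqref{sde} with $T\equiv\theta$. A \emph{local observable} is a smooth function $\varphi$ of finitely many coordinates whose derivatives of all orders grow at most polynomially. Its translate by $y$ is written $\varphi_y$. Define the response kernel
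\begin{equation}\label{R}
R^{N,\varphi}_\theta(y,s)=\frac{\gamma}{\theta^2}\,\mu_{N,\theta}\big((p_0^2-\theta)P_s\varphi_y\big).
\end{equation}
If $T$ is close to $\theta$ near $(x,t)$, linear response suggests that
\begin{equation}\label{formal}
\E\varphi_x(\omega(t))\approx\mu_{N,\theta}(\varphi)+\sum_y\int_0^\infty R_\theta^{N,\varphi}(y,s)\big(T_{x-y}(t-s)-\theta\big)\dif s .
\end{equation}
For $\varphi=j_0^i$ and smooth $T$, the right-hand side is $-\kappa(\theta)\partial_iT$ to leading order, with $\kappa$ as in \eqref{GK} below. Two things have to be proved: that \eqref{formal} holds with an error $o(1/N)$, and that the solution of \eqref{sc} does vary slowly.

\subsection{Main results: the heat equation and Fourier's law}
We assume that $U$ and $V$ are smooth and even, that they vanish at $0$, and that for some $m>0$:
\begin{description}
\item[(H$_1$)] $V''\ge m$, and all derivatives of $V$ of order at least two are bounded;
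\item[(H$_2$)] $U''\ge m$, and $U$ is the sum of a polynomial and a function whose derivatives of order at least two are bounded.
\end{description}
The $\phi^4$ crystal is the case $V(r)=r^2/2$ and $U(q)=aq^2+bq^4$ with $a,b>0$. Set
\begin{equation}\label{GK}
\begin{gathered}
\mu_\theta(\varphi)=\lim_{N\to\infty}\mu_{N,\theta}(\varphi),\qquad \en(\theta)=\mu_\theta(h_0),\\
\kappa(\theta)=\lim_{N\to\infty}\frac1{\theta^2}\int_0^\infty\sum_{x\in\Lambda_N}\mu_{N,\theta}\big(j^1_0P_sj^1_x\big)\dif s,\qquad \Psi(\theta)=\int_1^\theta\kappa .
\end{gathered}
\end{equation}
With $\Omega=\{X\in\TT^d:X_1\notin\Gamma\}$, the limit equation is
\begin{equation}\label{heat}
\left\{\begin{aligned}
&\partial_t\,\en(\Theta)=\Delta\Psi(\Theta)=\operatorname{div}\big(\kappa(\Theta)\nabla\Theta\big)&&\text{in }(0,\infty)\times\Omega,\\
&\Theta(t,X)=\Theta_0(X)&&\text{if }t=0\text{ or }X\notin\Omega .
\end{aligned}\right.
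\end{equation}
Solutions are positive continuous functions that satisfy $\partial_t\en(\Theta)=\Delta\Psi(\Theta)$ in the sense of distributions.

\begin{theorem}\label{main}
Assume {\bf(H$_1$)} and {\bf(H$_2$)}, and let $d\ge1$ and $\gamma>0$.

\smallskip\noindent
(i) (coefficients) The limits in \eqref{GK} exist. The function $\en$ is $C^1$ with $\en'\ge1/2$, and $\kappa$ is continuous and strictly positive. Equation \eqref{heat} has a unique solution $\Theta$.

\smallskip\noindent
(ii) (heat equation and local equilibrium) The system \eqref{sde}--\eqref{sc} has a unique solution with locally bounded temperatures, and
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \max_{x\in\Lambda_N}\big|T_x(N^2t)-\Theta(t,x/N)\big|=0 .
\]
For every local observable $\varphi$,
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \max_{x\in\Lambda_N}\big|\E\varphi_x(\omega(N^2t))-\mu_{\Theta(t,x/N)}(\varphi)\big|=0 .
\]

\noindent
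(iii) (Fourier's law) For $\psi\in C_c^\infty((0,\infty)\times\TT^d)$ put
\[
J_N^i(\psi,t_0)=\frac1{N^{d}}\sum_x\int\psi(t,x/N)\,N\,\E j^i_x\big(\omega(N^2(t_0+t))\big)\dif t .
\]
Then
\[
\lim_{N\to\infty}\ \sup_{t_0\ge0}\Big|J_N^i(\psi,t_0)-\iint\Psi(\Theta(t_0+t,X))\,\partial_i\psi(t,X)\,\dif X\dif t\Big|=0 .
\]
\end{theorem}

Because the convergence is uniform in time, the long time limit may be taken first.

\begin{corollary}\label{steady}
Let $\Gamma=\{0,\frac12\}$, and let $\Theta_0$ equal the constants $\theta_L$ and $\theta_R$ on these two planes. If $\psi$ is supported in $\{0<X_1<\frac12\}$ and has integral one, then
\[
\lim_{N\to\infty}\ \limsup_{t_0\to\infty}\Big|J^1_N(\psi,t_0)-2\int_{\theta_R}^{\theta_L}\kappa(\theta)\dif\theta\Big|=0 .
\]
\end{corollary}

\begin{remark}
The friction is fixed, and energy is conserved only on average. We make no claim about the Hamiltonian system or about noises that conserve energy pathwise. We obtain no rate of convergence. Corollary \ref{steady} concerns the long time behaviour of the dynamics; it does not classify the stationary profiles of \cite{BLLO}.
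\end{remark}

Section 2 outlines the method. Section 3 contains moment bounds and estimates for the Kolmogorov equation. Section 4 studies the response kernels. The non-autonomous system is treated in Section 5, and Theorem \ref{main} is proved in Section 6.

\medskip\noindent{\bf Notations.}
Fix any interval $I=[\theta_-,\theta_+]\subset(0,\infty)$ whose interior contains the range of $\Theta_0$. Constants $c,C,C_n$ may depend on the data, on $I$ and on the observable. They do not depend on $N$, on time, on $\theta\in I$ or on the truncation level $K\ge2$ introduced below. Constant factors are absorbed in $K^C$. On $\Lambda_N$, $|x-y|$ is the torus distance. Configurations and profiles are extended periodically to $\Z^d$. Kernels such as \eqref{R} are instead placed on a box centred at $0$ and extended by zero. The generator of $P_s$ is $L=A+\gamma S$, where
\[
A=p\cdot\nabla_q-\nabla\Phi\cdot\nabla_p,\qquad S=\theta\Delta_p-p\cdot\nabla_p .
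\]
Its adjoint in $L^2(\mu_{N,\theta})$ is $L^*=-A+\gamma S$.

\section{Idea of method: freezing the temperatures}

The proof has four steps.

\smallskip\noindent{\bf Step 1.} We truncate $U$ at a level $K$ and estimate the Kolmogorov equation of the frozen system. The derivatives of its solution are bounded by a power of $K$ for all times and in all volumes. The speed of propagation and the inverse mixing rate are also bounded by powers of $K$. Later $K$ will be a small power of $N$.

\smallskip\noindent{\bf Step 2.} We drop \eqref{sc} and regard $T$ as a given function, so that \eqref{sde} is a classical non-autonomous SDE. If $T$ varies by $\eta$ on the microscopic scale, two applications of Duhamel's formula give \eqref{formal} with an error $N^\eps\eta^2$. For a profile that is macroscopically H\"older continuous of exponent $3/4$, $\eta$ is of order $N^{-3/4}$. The error is then much smaller than the current.

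\smallskip\noindent{\bf Step 3.} We restore \eqref{sc} and stop the system when the H\"older seminorm of $T$ reaches a level $M$. Up to that time, Step 2 and the conservation law \eqref{cons} yield the heat equation.

\smallskip\noindent{\bf Step 4.} We show that a large level $M$ is never reached. Otherwise we rescale $T$ around a pair of points that nearly attains the seminorm. If their distance diverges, the limit solves a linear heat equation. If it stays bounded, the limit solves the linearization of \eqref{sc}. In both cases a Liouville theorem forces the limit to be constant, which is a contradiction. This way of proving regularity goes back to \cite{AL,Si}.

\section{Moment bounds and the Kolmogorov equation}

\subsection{Moments, well-posedness and Gibbs measures}
For a prescribed locally bounded $T\ge0$, equation \eqref{sde} has a unique global solution, since $H$ is a Lyapunov function. Write $L_t$ for its generator. Weighted energies of the following kind are classical \cite{LLL}.

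\begin{lemma}\label{mom}
Let $0\le T\le\theta_++1$ on $[0,t]$, and let the initial law be a local Gibbs measure with profile in $I$. Then $\E|\omega_x(t)|^n\le C_n$ for all $x$ and $n$.
\end{lemma}

\begin{proof}
The initial law is even and uniformly log-concave, so its coordinates have uniformly Gaussian tails \cite[Chapter 5]{BGL}. Let $w_y=e^{-a|y-x|}$ and
\[
Z=\sum_yw_y\big(h_y+\delta(p_yq_y+\gamma q_y^2/2)\big).
\]
Since $h_y\ge(p_y^2+mq_y^2)/2$, the function $Z$ is comparable to $\sum w_yh_y$ for small $\delta\le\gamma/2$. The current satisfies $|j^i_y|\le C(h_y+h_{y+e_i})$. Hence
\[
L_tZ\le\gamma\sum_yw_y(T_y-p_y^2)+\delta\sum_yw_y(p_y^2-q_y\partial_{q_y}\Phi)+CaZ .
\]
Convexity gives $qU'(q)\ge U(q)$ and $rV'(r)\ge V(r)$, so that
\[
\sum_y w_yq_y\partial_{q_y}\Phi\ge\sum_y w_y(h_y-p_y^2/2)-CaZ .
\]
For $a$ small we obtain $L_tZ\le-cZ+C$. Also $|\nabla_pZ|^2\le CZ$. Therefore $L_tZ^n\le-cZ^n+C_n$, and the claim follows.
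\end{proof}

\begin{lemma}\label{wp}
The system \eqref{sde}--\eqref{sc} has a unique solution with locally bounded $T$, and $T$ is continuous.
\end{lemma}

\begin{proof}
Fix $N$ and a finite time interval; in this proof constants depend on both. Put $T^0_x=\Theta_0(x/N)$. Let $\omega^{n}$ solve \eqref{sde} with temperatures $T^{n-1}$, and define $T^{n}$ from $\omega^{n}$ by \eqref{sc}. Since
\[
\E H(\omega^{n+1}(t))\le C+2\gamma\int_0^t\E H(\omega^n(s))\dif s,
\]
the $T^n$ are uniformly bounded.

Let $\omega,\omega'$ be the solutions for two bounded profiles $T,T'$. For small $c$ we have $L_te^{cH}\le Ce^{cH}$, so $\E e^{cH}$ stays bounded along both. By {\bf(H$_2$)}, $U''=o(U)$ at infinity. As the noise is additive, Gronwall's lemma gives, for every $\delta>0$,
\[
|\omega(t)-\omega'(t)|\le C_\delta\,e^{\delta\int_0^t(H(\omega)+H(\omega'))\dif s}\sup_{s\le t}\Big|\int_0^s(\sqrt T-\sqrt{T'})\,\dif W\Big| .
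\]
For small $\delta$, the inequalities of Cauchy--Schwarz, Jensen and Doob give
\[
\E|\omega(t)-\omega'(t)|^2\le C\int_0^t|\sqrt T-\sqrt{T'}|^2\dif s .
\]
The left-hand side dominates $\sum_x(\|p_x(t)\|_{L^2}-\|p'_x(t)\|_{L^2})^2$. Hence $\sqrt{T^n}$ converges uniformly, and the solution is unique.
\end{proof}

\begin{lemma}\label{coup}
Let $N\le N'$, and consider local Gibbs measures on $\Lambda_N$ and $\Lambda_{N'}$ with profiles $\vartheta,\vartheta'$ in $I$. There is a coupling such that, for all $y\in\Z^d$,
\[
\E|\omega_y-\omega'_y|^2\le C\sum_{z\in\Z^d}e^{-c|z-y|}\Big(|\vartheta_z-\vartheta'_z|^2+\mathbf 1_{N\ne N'}\mathbf 1_{|z|\ge N/2}\Big).
\]
\end{lemma}

\begin{proof}
The momenta are independent Gaussian variables, and we couple them by rescaling. The positions have density proportional to $e^{-\Phi^\vartheta}$, where $\Phi^\vartheta$ is $\Phi$ with each term multiplied by a number in $[1/\theta_+,1/\theta_-]$. Run the stationary diffusions $\dif q=-\nabla\Phi^\vartheta\dif t+\sqrt2\,\dif W$ for both measures. Use periodic noises that agree on $\{|z|<N/2\}$, and everywhere if $N=N'$.

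Let $\xi=q-q'$ and $w_z=e^{-a|z-y|}$. On each bond,
\[
(\xi_{z'}-\xi_z)(w_{z'}\xi_{z'}-w_z\xi_z)\ge-Ca\,(w_z\xi_z^2+w_{z'}\xi_{z'}^2).
\]
Since $U''\ge m$ and $0\le V''\le C$, for $a$ small this gives
\[
\sum_zw_z\xi_z\big(\partial_z\Phi^\vartheta(q)-\partial_z\Phi^\vartheta(q')\big)\ge c\sum_zw_z\xi_z^2 .
\]
The $L^2$ norm of $\partial_z(\Phi^\vartheta-\Phi^{\vartheta'})(q')$ is at most $C\max_{|z'-z|\le1}|\vartheta_{z'}-\vartheta'_{z'}|$. It\^o's formula now bounds $\limsup_{t\to\infty}\E\sum_zw_z\xi_z^2$ by the right-hand side of the claim. Any limit point of the joint law as $t\to\infty$ is a suitable coupling.
\end{proof}

In particular $\mu_{N,\theta}(\varphi)$ converges uniformly in $\theta\in I$ to a continuous limit.

\subsection{Kolmogorov equation: long time estimates}
Let $\chi$ be an even smooth function with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$. For $K\ge2$ define $U_K$ by $U_K(0)=U_K'(0)=0$ and
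\[
U_K''(q)=\chi(q/K)U''(q)+(1-\chi(q/K))m .
\]
Then $U_K''\ge m$ and $|U'-U_K'|\le|U'|\mathbf 1_{|q|>K}$. Replace $U$ by $U_K$ in the frozen system. Denote the resulting potential, generator, semigroup and Gibbs measure by $\Phi_K$, $\cL$, $Q_t$ and $\nu$.

For $f\in C_b^\infty$, with $|\cdot|$ the Hilbert--Schmidt norm, let
\begin{gather*}
\|f\|_k=\sum_{l=0}^k\sup_\omega|\nabla^lf|,\\
\|f\|_{k,x}^2=\sup_\omega\sum_{l=1}^k\sum_{a_1,\dots,a_l}e^{2\max_i|a_i-x|}\,|\partial_{a_1}\cdots\partial_{a_l}f|^2 .
\end{gather*}
The $a_i$ run over the $2N^d$ coordinates, and $|a-x|$ is the distance from the site of $a$ to $x$.

The proof below uses Villani's twisted gradient \cite{Vi}. Combining a logarithmic Sobolev inequality with finite speed of propagation is a familiar device for spin systems \cite{SZ}.

\begin{theorem}\label{kol}
For $1\le k\le4$, $t\ge0$ and $f\in C_b^\infty$,
\begin{align}
\|Q_tf\|_{k,x}&\le e^{K^Ct}\|f\|_{k,x},\label{k1}\\
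\|Q_tf\|_k&\le K^C\|f\|_k,\label{k2}\\
|Q_tf(\omega)-\nu(f)|&\le K^CN^{d/2}(1+|\omega|)\,e^{-t/K^C}\|f\|_1 .\label{k3}
\end{align}
\end{theorem}

\begin{proof}
Let $B=K^C$ bound $1+\gamma$ and the derivatives of $U_K$ and $V$ of orders $2$ to $5$. The function $u=Q_tf$ belongs to $C_b^\infty$, locally uniformly in $t$.

\smallskip\noindent{\it i) Propagation.} If $\mathsf b$ is the drift of $\cL$, then
\begin{equation}\label{comm}
(\partial_t-\cL)\,\partial_{a_1}\cdots\partial_{a_l}u=\sum_{\emptyset\ne J\subset\{1,\dots,l\}}\sum_{a}(\partial_{a_J}\mathsf b_a)\,\partial_a\partial_{a_{J^c}}u .
\end{equation}
The coefficient $\partial_{a_J}\mathsf b_a$ depends only on $q$ and is bounded by $CB$. It vanishes unless all sites of $a_J$ are within distance one of the site of $a$. So every row and every column of this linear system has a bounded number of entries, and linked entries have comparable weights. The weighted sum $Y$ that defines $\|u\|^2_{k,x}$ therefore satisfies $(\partial_t-\cL)Y\le CBY$. The maximum principle gives \eqref{k1}.

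\smallskip\noindent{\it ii) Uniform bounds.} For $\lambda\ge B$ let $\cQ(a,b)=|a-\lambda b|^2+\lambda^2|b|^2$, which is comparable to $|a|^2+\lambda^2|b|^2$. Its derivative in the direction $(-\Phi_K''b,\ a-\gamma b)$ is at most
\begin{equation}\label{twist}
-2\lambda|a|^2+C\lambda^2|a||b|+C\lambda^3|b|^2\le-\lambda|a|^2+C\lambda^3|b|^2 .
\end{equation}
Put $m_l=\sup_{t\ge0}\|Q_tf\|_l$, so that $m_0=\|f\|_0$. Suppose that $l\le3$ and $m_l<\infty$. Let $w=\nabla^lu$, $a=\nabla_qw$, $b=\nabla_pw$ and $g=(\partial_t-\cL)w$. Then
\[
(\partial_t-\cL)a=-\Phi_K''b+\nabla_qg,\qquad(\partial_t-\cL)b=a-\gamma b+\nabla_pg .
\]
By \eqref{comm},
\[
|g|\le CBm_l,\qquad|\nabla_qg|\le CB(|a|+m_l),\qquad|\nabla_pg|\le CB(|b|+m_l).
\]
As $\cQ$ is convex, \eqref{twist} yields
\[
(\partial_t-\cL)\cQ(a,b)\le(CB-\lambda)|a|^2+C\lambda^3|b|^2+C\lambda^3m_l^2 .
\]
Moreover $(\partial_t-\cL)|w|^2\le-2\gamma\theta|b|^2+CBm_l^2$. Take $\lambda=C_1B$ and $Z=\cQ(a,b)+C_2\lambda^3|w|^2$, with $C_1$ and $C_2$ large. Then
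\[
(\partial_t-\cL)Z\le-Z+C\lambda^4m_l^2 .
\]
The maximum principle gives $m_{l+1}\le C\lambda^2(m_l+\|f\|_{l+1})$, and \eqref{k2} follows by induction.

\smallskip\noindent{\it iii) Mixing.} Let $g\in C_b^\infty$ with $\inf g>0$ and $\nu(g)=1$. Put $g_t=Q_tg$ and
\[
\mathcal I_t=\nu\big(\cQ(\nabla_qg_t,\nabla_pg_t)/g_t\big),\qquad \mathcal H_t=\nu(g_t\log g_t).
\]
The map $(g,a,b)\mapsto\cQ(a,b)/g$ is convex, and $\mathcal H_t'=-\gamma\theta\,\nu(|\nabla_pg_t|^2/g_t)$. So \eqref{twist} gives $(\mathcal I_t+C_2\lambda^3\mathcal H_t)'\le-c\lambda\mathcal I_t$. By the Bakry--\'Emery criterion \cite{BGL}, $\mathcal H_t\le C\mathcal I_t$. Hence
\[
\mathcal H_t\le C\lambda^2e^{-ct/\lambda^2}\,\nu(|\nabla g|^2/g).
\]
By approximation this extends to densities $g\in C_c^\infty$. It also holds for the adjoint of $Q_t$, which is conjugate to $Q_t$ under $p\mapsto-p$.

Let $\rho$ be the law of $\omega+\delta\xi$, where $\delta\le1$ and the coordinates of $\xi$ are independent with density proportional to $\chi^2$. For $g=\dif\rho/\dif\nu$ we have
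\[
\nu(|\nabla g|^2/g)\le CB^2(N^d\delta^{-2}+|\omega|^2).
\]
By \eqref{k2} and Pinsker's inequality,
\[
|Q_tf(\omega)-\nu(f)|\le K^CN^{d/2}\Big(\delta+(\delta^{-1}+|\omega|)e^{-ct/(2\lambda^2)}\Big)\|f\|_1 .
\]
The choice $\delta=e^{-ct/(4\lambda^2)}$ proves \eqref{k3}.
\end{proof}

For a local observable $\varphi$, let $\varphi^K$ be its product with $\chi(\cdot/K)$ in each of its variables. Write $\nabla_y=(\partial_{q_y},\partial_{p_y})$. Estimates \eqref{k1} and \eqref{k2} give
\begin{equation}\label{cone}
|\nabla_yQ_s\varphi_x^K|+|\nabla^2_yQ_s\varphi_x^K|\le K^C\min\big(1,e^{K^Cs-|y-x|}\big).
\end{equation}

\begin{corollary}\label{comp}
For every $n$, $\|P_s\varphi-Q_s\varphi^K\|_{L^2(\mu_{N,\theta})}\le C_n(1+s)^{d+1}K^{-n}$.
\end{corollary}

\begin{proof}
The $L^2(\mu_{N,\theta})$ norms of $\varphi-\varphi^K$ and of $(U'-U_K')(q_y)$ decay faster than any power of $K$. By It\^o's formula,
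\[
P_s\varphi^K-Q_s\varphi^K=\int_0^sP_r\Big(\sum_y(U_K'-U')(q_y)\,\partial_{p_y}Q_{s-r}\varphi^K\Big)\dif r .
\]
The semigroup $P_r$ contracts $L^2(\mu_{N,\theta})$, and the right-hand side of \eqref{cone} sums over $y$ to at most $K^C(1+s)^d$.
\end{proof}

\section{Response kernels of the frozen system}

\subsection{Decay and sum rules}
We use the convex case of a theorem of Cao, Lu and Wang \cite[Theorem 1]{CLW}. Let $\mathcal U\in C^2(\R^n)$ be convex. Suppose that its Gibbs measure has spectral gap at least $m$, that $H^1$ of this measure embeds compactly in $L^2$, and that for some $M_0$,
\[
|\nabla^2\mathcal U|^2\le M_0^2(n+|\nabla\mathcal U|^2),\qquad\Delta\mathcal U\le M_0n+\tfrac14|\nabla\mathcal U|^2 .
\]
Then the kinetic Langevin semigroup with friction $\gamma$ has norm at most $Ce^{-cs}$ on centred $L^2$ functions, where $C$ and $c$ depend only on $m$ and $\gamma$.

This applies to $\mathcal U=\Phi(\sqrt\theta\,\cdot)/\theta$. Uniform convexity gives the gap and the compactness. The two inequalities follow from $|U''|\le C(1+|U'|)$, from $|\nabla\Phi(q)|\ge m|q|$, and from the Lipschitz continuity of $V'$. Thus
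\begin{equation}\label{gap}
\|P_sf-\mu_{N,\theta}(f)\|_{L^2(\mu_{N,\theta})}\le Ce^{-cs}\|f\|_{L^2(\mu_{N,\theta})}.
\end{equation}

\begin{proposition}\label{ker}
Let $\psi$ be $p_0^2-\theta$ or $j_0^l$, and let $C^N_\theta(y,s)=\mu_{N,\theta}(\psi P_s\varphi_y)$. For every $n$,
\begin{equation}\label{decay}
|C^N_\theta(y,s)|\le C_n(1+|y|+s)^{-n}.
\end{equation}
For each $(y,s)$, $C^N_\theta(y,s)$ converges as $N\to\infty$, uniformly in $\theta\in I$, to a limit that is continuous in $\theta$.
\end{proposition}

\begin{proof}
By \eqref{gap} it suffices to prove \eqref{decay} for large $|y|$ and $s\le|y|^{1/2}$. Gaussian integration by parts in $p$ and \eqref{cone} give
\[
|\mu_{N,\theta}(\psi Q_s\varphi_y^K)|\le K^Ce^{K^Cs-|y|}.
\]
Choose $K$ with $K^C=|y|^{1/4}$ and apply Corollary \ref{comp}.

For the second claim, Corollary \ref{comp} allows us to replace $P_s\varphi_y$ by $Q_s\varphi_y^K$ with $K$ fixed. Couple the initial data for $(N,\theta)$ and $(N',\theta')$ by Lemma \ref{coup}, and use noises that agree on $\{|z|<N/2\}$. The truncated drift is Lipschitz for the norm $(\sum_ze^{-|z|}|\omega_z|^2)^{1/2}$. By Gronwall's lemma, the mean square distance of the two solutions at time $s$ in this norm is at most $C_{K,s}(|\theta-\theta'|^2+e^{-cN})$. Hence $C^N_\theta(y,s)-C^{N'}_{\theta'}(y,s)\to0$ as $N,N'\to\infty$ and $\theta-\theta'\to0$.
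\end{proof}

By dominated convergence, $\kappa$ exists and is continuous. Write $R^\varphi_\theta=\lim_NR_\theta^{N,\varphi}$, and abbreviate $R_\theta=R_\theta^{p_0^2}$. For $k\in[-\pi,\pi]^d$ and $\sigma\in\R$ define
\[
D_\theta(k,\sigma)=1-\sum_y\int_0^\infty R_\theta(y,s)e^{-\ii k\cdot y-\ii\sigma s}\dif s .
\]

\begin{lemma}\label{sum}
We have
\begin{gather}
\sum_y\int_0^\infty R^{N,\varphi}_\theta(y,s)\dif s=\frac{\dif}{\dif\theta}\mu_{N,\theta}(\varphi),\label{s0}\\
\sum_y\int_0^\infty y_l\,R^{j_0^i}_\theta(y,s)\dif s=\kappa(\theta)\delta_{il},\label{s1}\\
\gamma D_\theta(k,0)=\kappa(\theta)|k|^2+O(|k|^3).\label{s2}
\end{gather}
In particular, $R_\theta$ has total mass one, $R_\theta^{N,j_0^i}$ has total mass zero, and $\en\in C^1$ with $\en'\ge1/2$.
\end{lemma}

\begin{proof}
With $\operatorname{div}j_x=\sum_l(j^l_x-j^l_{x-e_l})$,
\begin{equation}\label{Lh}
Lh_x=-\operatorname{div}j_x-\gamma(p_x^2-\theta),\qquad L^*h_x=\operatorname{div}j_x-\gamma(p_x^2-\theta).
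\end{equation}
So $\gamma\sum_x(p_x^2-\theta)=-L^*H$. By translation invariance and \eqref{gap}, the left-hand side of \eqref{s0} equals $\theta^{-2}\operatorname{Cov}(H,\varphi)$, which is the right-hand side. For $\varphi=h_0$ this is $\theta^{-2}N^{-d}\operatorname{Var}H\ge1/2$. It converges uniformly on $I$, which proves the claim about $\en$.

Let $\rho^i(y)=\int_0^\infty R_\theta^{j_0^i}(y,s)\dif s$ and $c^{il}(y)=\lim_N\theta^{-2}\int_0^\infty\mu_{N,\theta}(j_0^lP_sj^i_y)\dif s$. Since $\mu_{N,\theta}(h_0j^i_y)=0$ by parity in $p$, the second identity in \eqref{Lh} gives
\[
\rho^i(y)=\sum_l\big(c^{il}(y)-c^{il}(y+e_l)\big).
\]
Therefore $\sum_yy_l\rho^i(y)=\sum_yc^{il}(y)$. By the reflection and permutation symmetries of the lattice, this equals $\kappa\delta_{il}$.

Finally, apply $P_s$ to the first identity in \eqref{Lh}, pair it with $\gamma\theta^{-2}(p_0^2-\theta)$, and integrate in $s$. Since $R_\theta^{h_0}(y,0)=\gamma\mathbf 1_{y=0}$, we get
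\[
\gamma\Big(\mathbf 1_{y=0}-\int_0^\infty R_\theta(y,s)\dif s\Big)=\sum_i\big(\rho^i(y)-\rho^i(y-e_i)\big).
\]
The Fourier transform of $\rho^i$ is $-\ii\kappa k_i+O(|k|^2)$, and \eqref{s2} follows.
\end{proof}

\subsection{Coercivity and a Liouville theorem}
Positivity of the static response matrix in a finite volume is shown in \cite[Theorem 5]{BLLO}. We need a bound that is uniform in the volume and holds at all frequencies.

\begin{proposition}\label{coer}
We have $\operatorname{Re}D_\theta(k,\sigma)\ge c\min(1,|k|^2+\sigma^2)$. Consequently $\kappa\ge c$ on $I$.
\end{proposition}

\begin{proof}
It suffices to prove the bound for the symbol $D$ of the finite torus, with $k\in2\pi N^{-1}\Z^d$. Let $\langle f,g\rangle=\mu_{N,\theta}(\bar fg)$ and
\[
\zeta=N^{-d/2}\sum_ye^{-\ii k\cdot y}(p_y^2-\theta),\qquad F=\int_0^\infty e^{-\ii\sigma s}P_s\zeta\,\dif s .
\]
Then $(\ii\sigma-L)F=\zeta$, $\|\zeta\|^2=2\theta^2$, $S\zeta=-2\zeta$ and $1-D=\gamma\theta^{-2}\langle\zeta,F\rangle$. Decompose $F$ orthogonally as
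\[
F=\beta\zeta+G(q)+F',\qquad\beta=\frac{1-D}{2\gamma},
\]
where $G$ is the conditional expectation of $F$ given $q$.

The space $C_c^\infty$ is a core for $L$ \cite[Section 5.2]{HN}, so $\operatorname{Re}\langle F,\zeta\rangle=\gamma\theta\|\nabla_pF\|^2$. By the Gaussian Poincar\'e inequality this is at least $4\gamma\theta^2|\beta|^2+\gamma\|F'\|^2$. Rearranging,
\begin{equation}\label{pass}
\operatorname{Re}D\ge|D|^2+\gamma^2\theta^{-2}\|F'\|^2 .
\end{equation}
We may assume that $\operatorname{Re}D\le1/4$. Then $|\beta|\ge1/(4\gamma)$.

For a sum $\psi$ of local observables, the equation for $F$ gives
\begin{equation}\label{test}
\ii\sigma\langle\psi,F\rangle+\langle A\psi,F\rangle-\gamma\langle S\psi,F\rangle=\langle\psi,\zeta\rangle .
\end{equation}
First take $\psi=\zeta$. The function $A\zeta$ is linear in $p$, and $\|A\zeta\|\le C$. We find $\ii\sigma\beta=D-\langle A\zeta,F'\rangle/(2\theta^2)$, so that $\sigma^2\le C\operatorname{Re}D$ by \eqref{pass}.

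Next fix $e=e_i$ and take
\[
\psi=N^{-d/2}\sum_ye^{-\ii k\cdot y}\psi_y,\qquad\psi_y=p_y\,\partial_{q_{y+e}}\Phi-p_{y+e}\,\partial_{q_y}\Phi .
\]
In $A\psi_y$ the products of forces cancel. What remains is
\[
(p_{y+e}^2-p_y^2)\,V''(q_{y+e}-q_y)
\]
plus finitely many terms $p_zp_{z'}g(q)$ with $z\neq z'$ near $y$. So $\psi_y$ and $A\psi_y$ have conditional mean zero given $q$. It follows that $\|\psi\|+\|A\psi\|\le C$, that $\langle A\psi,G\rangle=0$, and that
\[
|\langle A\psi,\zeta\rangle|=2\theta^2\mu_{N,\theta}\big(V''(q_e-q_0)\big)\,|e^{\ii k_i}-1|\ge c|k_i| .
\]
Since $\psi$ is linear in $p$, \eqref{test} becomes
\[
\beta\langle A\psi,\zeta\rangle=-(\ii\sigma+\gamma)\langle\psi,F'\rangle-\langle A\psi,F'\rangle .
\]
We already know that $|\sigma|\le C$. Hence $k_i^2\le C\|F'\|^2\le C\operatorname{Re}D$. The bound on $\kappa$ follows from \eqref{s2}.
\end{proof}

For $u$ on $\mathcal D=\Z^d\times(-\infty,0]$ put
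\[
R_\theta*u(x,t)=\sum_y\int_0^\infty R_\theta(y,s)u(x-y,t-s)\dif s .
\]

\begin{theorem}\label{liou}
Let $\mathcal Z$ be empty or a plane $\{x_1=b\}$. Let $u$ be continuous on $\mathcal D$ with $|u(x,t)|\le C(1+|x|+|t|)^{3/4}$. Suppose that $u$ is constant on $\mathcal Z\times(-\infty,0]$ and that $u=R_\theta*u$ elsewhere. Then $u$ is constant.
\end{theorem}

\begin{proof}
Since $R_\theta$ has mass one, we may assume that $u=0$ on $\mathcal Z$. For $r\ge1$ let $w=(1+|x|/r+|t|/r)^{-d-2}$, and extend $v=wu$ by zero to positive times. The norm of $v$ in $L^2(\Z^d\times\R)$ satisfies $\|v\|^2\le Cr^{d+3}$. For space-time points $z$ and $\ell$,
\[
|w(z)-w(z-\ell)|\le Cr^{-1}(1+|\ell|)^{d+3}w(z-\ell).
\]
The product $u\,(u-R_\theta*u)$ vanishes on $\mathcal D$, and $R_\theta$ only looks into the past. So \eqref{decay} and Young's inequality give
\[
\langle v,v-R_\theta*v\rangle=\langle v,\,w\,(R_\theta*u)-R_\theta*(wu)\rangle\le Cr^{-1}\|v\|^2 .
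\]
By Plancherel's theorem and Proposition \ref{coer}, the left-hand side is at least $c_\ell\|v-v(\cdot-\ell)\|^2$. Let $\ell=(y,s)$ with $s\ge0$, and put $\delta_\ell u=u-u(\cdot-\ell)$. We have shown that
\[
\|w\,\delta_\ell u\|^2_{L^2(\mathcal D)}\le C_\ell\,r^{-1}\|wu\|^2_{L^2(\mathcal D)} .
\]
If translation by $y$ preserves $\mathcal Z$, then $\delta_\ell u$ satisfies the same hypotheses as $u$. Iterating $d+4$ times and letting $r\to\infty$, we get $\delta_\ell^{d+4}u=0$. So $n\mapsto u(z-n\ell)$ is a polynomial of sublinear growth, hence constant. This finishes the proof if $\mathcal Z=\emptyset$.

Otherwise $u$ depends on $x_1$ only, and $u-R_\theta*u=g\,\mathbf 1_{x_1=b}$ for some number $g$. By \eqref{s2} and Proposition \ref{coer}, the function $(2-2\cos k)/D_\theta(ke_1,0)$ is smooth on the circle. It is therefore the Fourier transform of a rapidly decreasing sequence $\varrho$, with $\sum\varrho=\gamma/\kappa$. Convolving with $\varrho$ gives
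\[
2u(n)-u(n+1)-u(n-1)=g\,\varrho(n-b).
\]
The increments of $u$ thus have limits at $\pm\infty$, and these differ by $g\gamma/\kappa$. Sublinear growth forces both limits to vanish. Hence $g=0$ and $u$ is constant.
\end{proof}

\section{The non-autonomous crystal}

In this section $T$ is prescribed. For a profile with values in $I$ define
\begin{equation}\label{cR}
\cR^\varphi[T](x,t)=\mu_{N,\theta}(\varphi)+\sum_y\int_0^\infty\!\!\int_\theta^{T_{x-y}(t-s)}R_\vartheta^{N,\varphi}(y,s)\,\dif\vartheta\,\dif s .
\end{equation}
By \eqref{s0}, the right-hand side does not depend on $\theta\in I$.

\begin{theorem}\label{nonaut}
Let $\varphi$ be a local observable and $\eps>0$. There is $N_0$ such that the following holds for all $N\ge N_0$, $x\in\Lambda_N$, $t\ge0$ and $\eta\in[1/N,1]$. Let $T:\Lambda_N\times(-\infty,t]\to I$ be continuous, with $T_y(s)=\Theta_0(y/N)$ for $s\le0$ and
\[
|T_y(s)-T_x(t)|\le\eta\,(1+|y-x|+t-s)\qquad\text{for all }y\text{ and }s\le t .
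\]
Let $\omega$ solve \eqref{sde}, starting from the local Gibbs measure with profile $\Theta_0(\cdot/N)$. Then
\[
\big|\E\varphi_x(\omega(t))-\cR^\varphi[T](x,t)\big|\le N^\eps\big(\eta^2+N^{-1}\mathbf 1_{t\le N^\eps}\big).
\]
\end{theorem}

\begin{proof}
Let $K=N^{\eps_0}$. The exponents $C$ below do not depend on $\eps_0$, so it is enough to prove the estimate with $K^C$ in place of $N^\eps$. We call a term \emph{negligible} if it is $O(N^{-n})$ for every $n$, and write $\simeq$ for equality up to such terms. Fix $\tau=K^C\geq K$ so large that the exponential in \eqref{k3} is at most $e^{-K}$ at time $\tau$.

Call $f$ \emph{$k$-localized} if $\|f\|_k\le K^C$ and $\|f\|_{k,x}\le\exp(K^C)$. The function $\varphi_x^K$ is $4$-localized. By Theorem \ref{kol}, $Q_s$ preserves localization for $s\le2\tau$, with a larger $C$. The operator $\partial_{p_y}^2$ maps $4$-localized functions to $2$-localized ones, uniformly in $y$. If $f$ is $2$-localized, then
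\begin{equation}\label{locsum}
\sum_y(1+|y-x|)\big(\sup|\nabla_yf|+\sup|\nabla_y^2f|\big)\le K^C,
\end{equation}
and the part of the sum with $|y-x|>K^C$ is negligible.

\smallskip\noindent{\it i) Duhamel's formula.} Take a reference temperature $\theta\in I$ for $Q$, and put $\mu=\mu_{N,\theta}$ and $v=T-\theta$. Then
\[
L_s-\cL=\gamma\sum_yv_y(s)\partial_{p_y}^2+\sum_y(U_K'-U')(q_y)\partial_{p_y}.
\]
Let $f$ be $2$-localized, and let $0\le s_0\le s_1\le t$ with $s_1-s_0\le2\tau$. Apply It\^o's formula to $Q_{s_1-s}f(\omega(s))$. By Lemma \ref{mom}, the second sum contributes a negligible amount. Hence
\begin{equation}\label{duh}
\begin{split}
\E f(\omega(s_1))\simeq{}&\E\,Q_{s_1-s_0}f(\omega(s_0))\\
&+\gamma\sum_y\int_{s_0}^{s_1}v_y(s)\,\E\big[\partial^2_{p_y}Q_{s_1-s}f(\omega(s))\big]\dif s .
\end{split}
\end{equation}
The same formula for the stationary frozen system, together with \eqref{k3}, gives
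\begin{equation}\label{inv}
\mu(Q_sf)\simeq\mu(f)\simeq\nu(f),\qquad s\le2\tau .
\end{equation}

\noindent{\it ii) Times $t\ge2\tau$.} In this step we assume only that $T$ is continuous, that $0\le T\le\theta_++1$, and that $|v_y(s)|\le2\eta(1+|y-x|+t-s)$. Take $s_1\in[t-\tau,t]$ and $s_0=s_1-\tau$. By \eqref{k3}, Lemma \ref{mom} and \eqref{inv}, the first term on the right of \eqref{duh} is $\simeq\mu(f)$. By \eqref{locsum},
\begin{equation}\label{first}
|\E f(\omega(s_1))-\mu(f)|\le K^C\eta .
\end{equation}
Now use \eqref{duh} again with $f=\varphi_x^K$ and $s_1=t$. Only the sites with $|y-x|\le K^C$ matter, and for each of them we apply \eqref{first} to $\partial_{p_y}^2Q_{t-s}\varphi^K_x$. By Gaussian integration by parts and Corollary \ref{comp},
\[
\gamma\,\mu\big(\partial_{p_y}^2Q_s\varphi_x^K\big)=\gamma\theta^{-2}\mu\big((p_y^2-\theta)Q_s\varphi^K_x\big)\simeq R_\theta^{N,\varphi}(x-y,s),\qquad s\leq2\tau .
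\]
Replacing $\varphi^K$ by $\varphi$ has a negligible cost. By \eqref{decay}, so does extending the sum and the integral. Therefore
\begin{equation}\label{lin}
\Big|\E\varphi_x(\omega(t))-\mu(\varphi)-\sum_y\int_0^\infty R_\theta^{N,\varphi}(y,s)\,v_{x-y}(t-s)\dif s\Big|\le K^C\eta^2 .
\end{equation}

\noindent{\it iii) Times $t<2\tau$.} Here we choose $\theta=\Theta_0(x/N)$. Then
\[
|v_y(s)|\le K^C\eta\,(1+|y-x|+t-s).
\]
Take $s_0=0$. Lemma \ref{coup} couples $\omega(0)$ with a sample $\omega'$ of $\mu$ so that $\E|\omega_y(0)-\omega_y'|\le C(1+|y-x|)/N$. By \eqref{locsum} and \eqref{inv}, the first term on the right of \eqref{duh} is $\mu(f)+O(K^C/N)$. Since $\eta\ge1/N$, \eqref{first} holds for all $s_1\in[0,t]$. At negative times $|v_y|\le C|y-x|/N$, so these times contribute $O(1/N)$ to the integral in \eqref{lin}. Repeating step ii), we obtain \eqref{lin} with the additional error $K^C/N$.

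\smallskip\noindent{\it iv) Dependence on the reference temperature.} Let $\theta,\vartheta\in I$ with $|\theta-\vartheta|\le\eta'$, where $\eta'\in[1/N,1]$. Let $v$ be continuous with $0\le v\le\eta'$. Apply step ii) at time $2\tau$ to the two profiles $\theta+v$ and $\theta$, each with the two reference temperatures $\theta$ and $\vartheta$. Combining the four estimates gives
\[
\Big|\sum_y\int_0^\infty\big(R_\theta^{N,\varphi}-R_\vartheta^{N,\varphi}\big)(y,s)\,v_{x-y}(2\tau-s)\dif s\Big|\le K^C\eta'^2 .
\]
As $v$ is arbitrary, $\|R^{N,\varphi}_\theta-R^{N,\varphi}_\vartheta\|_{L^1}\le K^C\eta'$. For $\eta'>1$ this bound follows from \eqref{decay}.

Return to the profile in the statement. Take $\theta=T_x(t)$ if $t\ge2\tau$, and $\theta=\Theta_0(x/N)$ otherwise. For $|y|+s\le K$ we have $|T_{x-y}(t-s)-\theta|\le\eta':=K^C\eta$, and the remaining $(y,s)$ are negligible by \eqref{decay}. Up to negligible terms, \eqref{cR} thus differs from the linear expression in \eqref{lin} by at most
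\[
\int_{\vartheta\in I,\ |\vartheta-\theta|\le\eta'}\|R^{N,\varphi}_\vartheta-R^{N,\varphi}_\theta\|_{L^1}\dif\vartheta\le K^C\eta^2 .
\]
This completes the proof.
\end{proof}

\section{The self-consistent crystal}

\subsection{The limit equation}
If $\Gamma\ne\emptyset$, let $\Theta_\infty$ be the continuous function that equals $\Theta_0$ outside $\Omega$ and for which $\Psi(\Theta_\infty)$ is harmonic in $\Omega$. If $\Gamma=\emptyset$, let $\Theta_\infty$ be the constant with $\en(\Theta_\infty)=\int\en(\Theta_0)$. Call a solution of the first line of \eqref{heat} \emph{admissible} if it equals $\Theta_0$ outside $\Omega$ or, when $\Gamma=\emptyset$, if its total energy is $\int\en(\Theta_0)$. The following facts are classical.

\begin{lemma}\label{pde}
Equation \eqref{heat} has a unique solution, on $[0,\infty)$ and on every bounded time interval. It is uniformly continuous, takes values in $[\min\Theta_0,\max\Theta_0]$, and tends uniformly to $\Theta_\infty$ as $t\to\infty$. Every admissible solution on $(-\infty,0]\times\TT^d$ with values in $I$ equals $\Theta_\infty$.
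\end{lemma}

\begin{proof}
For the unknown $\en(\Theta)$, the equation is in divergence form with the continuous positive diffusivity $\kappa/\en'$. Smooth this coefficient. The maximum principle and the De Giorgi--Nash estimates up to the parabolic boundary \cite[Chapters III and V]{LSU} give in the limit a uniformly continuous solution with the stated range.

Let $\Theta,\Theta'$ be admissible, and put $f=\en(\Theta)-\en(\Theta')$ and $g=\Psi(\Theta)-\Psi(\Theta')$. Then $f(t)-f(s)=\Delta\int_s^tg$ in $\Omega$, and $g$ is continuous and vanishes outside $\Omega$. Let $\|f\|_{-1}^2=\langle f,(-\Delta)^{-1}f\rangle$, with Dirichlet conditions, or on functions of mean zero if $\Gamma=\emptyset$. Then
\[
\|f(t)\|_{-1}^2-\|f(s)\|_{-1}^2=-\Big\langle f(t)+f(s),\int_s^tg\Big\rangle .
\]
Hence $\frac{\dif}{\dif t}\|f\|_{-1}^2=-2\langle f,g\rangle\le-c\|f\|_{-1}^2$. This gives uniqueness. Taking $\Theta'=\Theta_\infty$ gives the remaining claims.
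\end{proof}

\subsection{Characterization of the limits}
From now on $T$ is given by \eqref{sde}--\eqref{sc}. We extend $T$ and $\Theta$ to negative times by their initial values. Define
\[
[T]_t=\sup_{x,y}\ \sup_{s,s'\le t}\ \frac{N^{3/4}\,|T_x(s)-T_y(s')|}{(1+|x-y|+|s-s'|^{1/2})^{3/4}} .
\]
This is a continuous function of $t$, and $[T]_0<M_*$ for a constant $M_*$ independent of $N$. For $M\ge M_*$ let
\[
t_N^M=\sup\big\{t\ge0:\ [T]_t\le M\text{ and }T_x(s)\in I\text{ for all }x\text{ and }s\le t\big\}.
\]
Suppose that $M\le\log N$ and $0\le t\le t_N^M$. Theorem \ref{nonaut} applies with $\eta=2MN^{-3/4}$ and $\eps=1/10$. For large $N$ it gives
\begin{equation}\label{exp}
\big|\E\varphi_x(\omega(t))-\cR^\varphi[T](x,t)\big|\le N^{-5/4}+N^{-9/10}\mathbf 1_{t\le N^{1/10}} .
\end{equation}
Choosing $\theta=T_x(t)$ in \eqref{cR}, we get in particular
\begin{equation}\label{le}
\big|\E\varphi_x(\omega(t))-\mu_{N,T_x(t)}(\varphi)\big|\le CMN^{-3/4}.
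\end{equation}

The next lemma treats the macroscopic and the intermediate scales together. Along a sequence $N\to\infty$, let $M\le\log N$, let $t_N\in[0,t_N^M]$ be finite, let $x_N\in\Z^d$, and let $\theta_N\to\theta$ in $I$. Let $r=r_N\le N$ tend to infinity, and let $a=a_N\ge(r/N)^{3/4}$. Put
\begin{equation}\label{uN}
u_N(S,X)=\frac{T_{x_N+rX}(t_N+r^2S)-\theta_N}{a},\qquad S\le0,\quad X\in r^{-1}\Z^d .
\end{equation}
We consider two cases. If $a\equiv1$, let $E(v)=\en(\theta+v)-\en(\theta)$ and $F(v)=\Psi(\theta+v)-\Psi(\theta)$. If $a\to0$, let $E(v)=\en'(\theta)v$ and $F(v)=\kappa(\theta)v$.

\begin{lemma}\label{resc}
Suppose that $|u_N|\le C(1+|X|+|S|)$, that $u_N$ converges locally uniformly to a continuous function $u$, and that $-t_N/r^2\to S_0\in[-\infty,0]$. Then, for $\psi\in C_c^\infty((S_0,0)\times\R^d)$,
\begin{equation}\label{flux}
r^{-d}\sum_X\int\psi(S,X)\,\frac ra\,\E j^i_{x_N+rX}\big(\omega(t_N+r^2S)\big)\dif S\longrightarrow\iint F(u)\,\partial_i\psi .
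\end{equation}
Moreover $\partial_SE(u)=\Delta F(u)$ in $(S_0,0)\times\R^d$, away from the limit points of the rescaled planes $r^{-1}(\cB_N-x_N)$.
\end{lemma}

\begin{proof}
We have $r/a\le r^{1/4}N^{3/4}\le N$. So the error in \eqref{exp} contributes to \eqref{flux} at most
\[
CN^{-1/4}+Cr^{1/4}N^{-3/20}\min(1,N^{1/10}r^{-2})\longrightarrow0 .
\]
Put
\[
g_N^\varphi(v;y,s)=\frac1a\int_{\theta_N}^{\theta_N+av}R_\vartheta^{N,\varphi}(y,s)\dif\vartheta .
\]
By \eqref{decay}, $|g_N^\varphi|\le C_n|v|(1+|y|+s)^{-n}$. For $\varphi=j_0^i$ the equilibrium mean vanishes, and $g_N^\varphi(v;\cdot,\cdot)$ has total mass zero for each $v$. After a change of variables, the main term in \eqref{flux} is therefore
\begin{multline*}
r^{-d}\sum_X\int\sum_y\int_0^\infty g_N^{j_0^i}\big(u_N(S,X);y,s\big)\\
\times r\Big[\psi\Big(S+\frac s{r^2},X+\frac yr\Big)-\psi(S,X)\Big]\dif s\,\dif S .
\end{multline*}
The factor $r[\cdots]$ tends to $y\cdot\nabla\psi$ and is bounded by $C(|y|+s)$. It is supported on two translates of $\operatorname{supp}\psi$, on which $|u_N|\le C(1+|y|+s)$. Dominated convergence, Proposition \ref{ker} and \eqref{s1} now give \eqref{flux}. The argument also applies to test functions that converge in $C^2$ and have a common compact support.

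Since $N^{-9/10}/a\to0$, estimates \eqref{exp} and \eqref{s0} show in the same way that
\[
a^{-1}\Big(\E h_{x_N+rX}\big(\omega(t_N+r^2S)\big)-\mu_{N,\theta_N}(h_0)\Big)\longrightarrow E(u(S,X))
\]
locally uniformly. Multiply \eqref{cons} by a test function $\psi$ that vanishes near the baths, and sum by parts. Apply \eqref{flux} to $r(\psi(S,X+e_i/r)-\psi(S,X))$. The result is $\iint\big(E(u)\partial_S\psi+F(u)\Delta\psi\big)=0$.
\end{proof}

\begin{lemma}\label{stop}
For every fixed $M\ge M_*$,
\[
\delta_N^M:=\sup_{t\le t_N^M}\max_x\big|T_x(t)-\Theta(t/N^2,x/N)\big|\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Take any finite times $t_N\in[0,t_N^M]$. Use \eqref{uN} with $r=N$, $a=1$, $x_N=0$ and $\theta_N=\theta$. Since $[T]_{t_N}\le M$, a subsequence of $u_N$ converges locally uniformly to a continuous periodic $u$, and $-t_N/N^2\to S_0$. By Lemma \ref{resc}, $\theta+u$ solves the first line of \eqref{heat} on $(S_0,0)\times\Omega$. It equals $\Theta_0$ outside $\Omega$.

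If $S_0>-\infty$, then $\theta+u$ equals $\Theta_0$ at time $S_0$. By Lemma \ref{pde} it equals $\Theta(\cdot-S_0,\cdot)$.

Let $S_0=-\infty$. When $\Gamma=\emptyset$, $\E H$ is conserved, and \eqref{le} shows that $\theta+u$ has total energy $\int\en(\Theta_0)$. So $\theta+u$ is admissible in all cases, and it equals $\Theta_\infty$. This is also the limit of $\Theta(t_N/N^2,\cdot)$.

In both cases the difference in the statement, evaluated at time $t_N$, tends to zero along the subsequence. As the times $t_N$ were arbitrary, the claim follows.
\end{proof}

\subsection{The H\"older bound is never attained}

\begin{proposition}\label{noblow}
There is $M$ such that $t_N^M=\infty$ for all large $N$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{stop} we can choose sequences $M\to\infty$ and $N\to\infty$ with
\[
M\le\log N,\qquad t_N^M<\infty,\qquad\delta_N^M\to0 .
\]
Then $T$ stays in the interior of $I$ up to time $t_N^M$. Hence $[T]_{t_N^M}=M$. Choose points $(x_N,t_N)$ and $(y_N,s_N)$, with $s_N\le t_N\le t_N^M$, at which the quotient that defines $[T]$ is at least $M/2$. Since $[T]_0<M_*$, we have $t_N>0$ for large $M$. Put
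\[
r=1+|x_N-y_N|+|t_N-s_N|^{1/2},\qquad a=M(r/N)^{3/4},\qquad\theta_N=T_{x_N}(t_N).
\]
Then $a/2\le|T_{y_N}(s_N)-\theta_N|\le\theta_+$, so $r/N\to0$. Because $\Theta$ is uniformly continuous and $\delta_N^M\to0$, it follows that $a\to0$. We pass to subsequences freely, and assume that $\theta_N\to\theta$.

The function \eqref{uN} satisfies $u_N(0,0)=0$ and
\begin{equation}\label{hold}
|u_N(S,X)-u_N(S',X')|\le\big(r^{-1}+|X-X'|+|S-S'|^{1/2}\big)^{3/4}.
\end{equation}
Also $|u_N|\ge1/2$ at a point with $|S|,|X|\le1$. So no locally uniform limit of $u_N$ is constant.

On the baths and at non-positive times, $T_x=\Theta_0(x/N)$. On bounded parts of this set, the oscillation of $u_N$ is at most $Cr/(Na)\to0$. Since $r/N\to0$, at most one bath plane stays at bounded distance after rescaling.

\smallskip\noindent{\it Case 1: $r\to\infty$.} By \eqref{hold}, $u_N$ converges locally uniformly to a continuous $u$ with $|u|\le(|X|+|S|^{1/2})^{3/4}$. The function $u$ is constant on the union of $\{S\le S_0\}$ and of the limiting plane; either set may be empty. Elsewhere Lemma \ref{resc} gives
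\[
\en'(\theta)\,\partial_Su=\kappa(\theta)\,\Delta u .
\]
Subtract the constant. If a plane is present, extend $u$ from each side of it by odd reflection. If $S_0>-\infty$, uniqueness for the Cauchy problem with polynomial growth shows that $u$ is constant. If $S_0=-\infty$, the same follows from the interior gradient estimate and the sublinear growth. This is a contradiction.

\smallskip\noindent{\it Case 2: $r$ is bounded.} We do not rescale space and time, and set
\[
\tilde u_N(y,s)=a^{-1}\big(T_{x_N+y}(t_N+s)-\theta_N\big),\qquad(y,s)\in\mathcal D .
\]
Then $|\tilde u_N|\le C(1+|y|+|s|)^{3/4}$. For $x\notin\cB_N$ and $t\le t_N$,
\[
T_x(t)=\cR^{p_0^2}[T](x,t)+O(N^{-9/10}).
\]
For $t\ge0$ this follows from \eqref{sc} and \eqref{exp}. For $t<0$ it follows from \eqref{decay} and the Lipschitz continuity of $\Theta_0$. Now take $\theta_N$ as reference temperature in \eqref{cR}, and divide by $a\ge N^{-3/4}$. Proposition \ref{ker} gives
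\[
\tilde u_N=R_\theta*\tilde u_N+o(1)
\]
locally uniformly off the baths.

The functions $R_\theta*\tilde u_N$ are locally equicontinuous, because translations are continuous in weighted $L^1$. So a subsequence of $\tilde u_N$ converges locally uniformly, and its limit satisfies the hypotheses of Theorem \ref{liou}. The limit is therefore constant, which is again a contradiction.
\end{proof}

We can now conclude.

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Since the interval $I$ was arbitrary, part (i) follows from Lemmas \ref{coup}, \ref{sum} and \ref{pde} and Propositions \ref{ker} and \ref{coer}. Well-posedness is Lemma \ref{wp}.

Take $M$ from Proposition \ref{noblow}. Lemma \ref{stop} gives the first limit in (ii). The second follows from it, from \eqref{le}, and from the uniform convergence of $\mu_{N,\theta}(\varphi)$ to a continuous limit.

For (iii), take any sequence $t_0^N\ge0$, and let $\psi$ be supported in $\{t<t_1\}$. By (ii) and the uniform continuity of $\Theta$, a subsequence satisfies the hypotheses of Lemma \ref{resc} with $r=N$, $a=1$, $x_N=0$ and $t_N=N^2(t_0^N+t_1)$. The limit $\theta+u$ is also the limit of $\Theta(t_0^N+t_1+\cdot,\cdot)$. Lift $\psi$ to $\R^d$ by a partition of unity. Then \eqref{flux} shows that the difference in (iii) tends to zero along this subsequence. As the sequence was arbitrary, (iii) holds.
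\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{steady}}]
By Lemma \ref{pde}, $\Theta(t,\cdot)\to\Theta_\infty$ uniformly. On $\{0<X_1<\frac12\}$ the function $\Psi(\Theta_\infty)$ is affine in $X_1$, with slope $2(\Psi(\theta_R)-\Psi(\theta_L))$. Apply Theorem \ref{main} (iii) and integrate by parts.
\end{proof}

\end{document}
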